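\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Sol}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\rx}{\mathsf x}
\newcommand{\ry}{\mathsf y}
\newcommand{\rt}{\mathsf t}
\newcommand{\rs}{\mathsf s}
\newcommand{\rr}{\mathsf r}

\title{A reversible chemical reaction network\\ without a non-equilibrium potential}
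\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a reversible, asiphonic and strongly endotactic mass action network whose stationary distributions obey no Large Deviation Principle (LDP) in the large volume limit. Along one sequence of volumes, all but an exponentially small part of the mass lies in one compact set. Along another it lies in a disjoint one. The mean transition time between the two sets has no Arrhenius exponent. Thus the infinite time horizon conclusions of Wentzell--Freidlin theory can fail for polynomial rates, although the sample path LDP holds. The construction also gives a trigonometric polynomial vector field on a torus whose Mather quotient contains an arc. This answers Mather's question on total disconnectedness in the negative, even for real analytic Lagrangians.
\end{abstract}

\section{Introduction}

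A well stirred reactor of volume $v$ is commonly modeled by a Markov jump process whose transitions are read off a Chemical Reaction Network (CRN). Much of the theory of such systems rests on two asymptotic relations. The stationary distribution should behave like $e^{-v\Phi(x)}$, for a function $\Phi$ called the non-equilibrium potential, and mean transition times should behave like $e^{v\Delta}$. The function $\Phi$ then takes the place of the free energy away from equilibrium \cite{GQ}.

The potential is known to exist for complex balanced networks and for birth and death models \cite{ACGW}. Agazzi, Dembo and Eckmann \cite{ADE} proved a sample path LDP for all Asiphonic Strongly Endotactic (ASE) networks, and \cite{PR,AAPR} relaxed their conditions at the boundary. To pass to an infinite time horizon, \cite[Assumption 4]{ADE} requires, following \cite[\S 6.2]{FW}, that the limit sets of the rate equation fall into finitely many classes of the quasi-potential. Unlike the ASE property, this cannot be read off the network. Recently all weakly reversible networks were shown to be positive recurrent \cite{CC,PDZ} and permanent \cite{OAI}. Since their rates are polynomials, one may hope that they all have a potential, with no finiteness hypothesis. We show that this is false.

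\subsection{The model and its stationary distributions}

A CRN on $d$ species is a finite set of reactions $y\rightharpoonup y'$ between complexes $y,y'\in\mathbb N_0^d$, each with a rate constant $k>0$. Under mass action kinetics, this reaction moves the concentration vector $X^v_t\in(v^{-1}\mathbb N_0)^d$ from $x$ to $x+v^{-1}(y'-y)$ at rate
\[
 v\,k\prod_{i=1}^d\prod_{j=0}^{y_i-1}\Big(x_i-\frac jv\Big).
\]
We only use the networks
\begin{equation}\label{e:net}
 y\rightleftharpoons y+e_i\,,\qquad y\in\mathbb N_0^d,\quad \|y\|_1\le m_0,\quad 1\le i\le d,
\end{equation}
where $e_i$ are the unit vectors. They are reversible, in the sense that the reverse of each reaction is present. They have no siphon, since they contain $\emptyset\rightharpoonup e_i$. They are strongly endotactic, since they have full rank and a single linkage class \cite{GMS}. Hence the sample path LDP of \cite[Theorem 1.6]{ADE} holds for every choice of rate constants.

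\begin{theorem}\label{t:main}
There is a network \eqref{e:net} with positive rate constants, having a unique stationary distribution $\pi_v$ for all large $v$, with the following properties. There are disjoint compact sets $\K_+,\K_-\subset(0,\infty)^d$, a point $x_*\in\K_-$, a constant $c>0$ and integers $v_n\uparrow\infty$ such that:
\begin{enumerate}
\item[(a)] For all large $n$,
\[
 \pi_{v_n}(\K_+)\ge1-e^{-cv_n}\ \text{ if $n$ is even},\qquad
 \pi_{v_n}(\K_-)\ge1-e^{-cv_n}\ \text{ if $n$ is odd}.
\]
\item[(b)] If $X^v_0\to x_*$ and $\tau_v$ is the hitting time of $\K_+$, then
\[
 \lim_{n\ \mathrm{even}}\frac1{v_n}\log\E\tau_{v_n}=0\,,\qquad
 \liminf_{n\ \mathrm{odd}}\frac1{v_n}\log\E\tau_{v_n}\ge c\,.
\]
\end{enumerate}
\end{theorem}

\begin{corollary}
The measures $\pi_v$ satisfy no LDP at rate $v$. The functions $\Phi_v(x)=-v^{-1}\log\pi_v(\lfloor vx\rfloor/v)$ fail to converge at every point of a non-empty open set.
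\end{corollary}

\begin{proof}
On compact subsets of $(0,\infty)^d$, stationarity bounds the ratio of $\pi_v$ at neighboring states. So $|\Phi_v(x)-\Phi_v(x')|\le C(|x-x'|+1/v)$ there. For odd $n$, some state in $\K_-$ has mass at least $v_n^{-d}/C$. Let $x_0$ be a limit point of these states. For $x$ near $x_0$ we get $\liminf_v\Phi_v(x)\le c/2$, while even $n$ give $\limsup_v\Phi_v(x)\ge c$. Likewise, a rate function would have to vanish somewhere on $\K_-$ and be at least $c$ off $\K_+$.
\end{proof}

\begin{remark}
Theorem \ref{t:main} concerns the interior of the orthant, where all rates are positive. No species with few molecules is involved. It is a counterpart, on the exponential scale, of chaotic temperature dependence for Gibbs measures \cite{vER,CH}. The integers $d$ and $m_0$ are very large, and the rate constants are specially chosen. We do not know whether the potential exists for almost all rate constants.
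\end{remark}

\subsection{Quasi-potential and the Mather quotient}

Behind Theorem \ref{t:main} lies a continuum of classes of the quasi-potential. For a vector field $\hat b$ on a flat torus, let $\V(p,p')$ be the infimum of $\frac12\int|\dot\gamma-\hat b(\gamma)|^2dt$ over paths $\gamma$ from $p$ to $p'$ of duration at least one. The \emph{Aubry set} is $\{p:\V(p,p)=0\}$. On it $\V(p,p')+\V(p',p)$ is a pseudo-metric, and the resulting metric space is the \emph{Mather quotient} of the Lagrangian $\frac12|\dot p-\hat b(p)|^2$.

Mather proved that this quotient is totally disconnected in low dimensions, and asked whether it is so for all $C^\infty$ Tonelli Lagrangians \cite{Ma1,Ma2}. See \cite{FFR} for the question and for further positive results. The examples with non-trivial components in \cite{BIK,Ma2} have finite smoothness and rest on Whitney's counterexample to Sard's theorem \cite{Wh}.

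\begin{theorem}\label{t:mather}
There is a vector field on a torus, with trigonometric polynomial components, whose Mather quotient contains an arc.
\end{theorem}

\subsection{Outline of the construction}

The phase difference of two period doubling attractors is a $2$-adic integer. A perturbation of size $\eta$, however long it acts, leaves about $\log(1/\eta)$ of its digits unchanged (Section \ref{s:reg}). We use such phase differences as the registers of a counter machine (Section \ref{s:mach}). The interleaved digits of $D$ registers encode a number $u\in[0,1]$. In each cycle the machine chooses an index $n$ and adds to $u$ a step of sign $(-1)^n$, whose size decreases rapidly with $n$. Larger steps need stronger noise.

For large $D$, a cycle with noise of size $\eta$ changes $u$ by $O(\eta^2)$. Such noise has probability $e^{-cv\eta^2}$, so moving $u$ has a positive large deviations cost in both directions. At a given volume, however, sufficiently small steps are free, and the largest free step determines the drift of $u$. Its sign alternates as $v$ grows. Section \ref{s:proof} realizes the machine as a network \eqref{e:net} and proves Theorem \ref{t:main}. Section \ref{s:mather} proves Theorem \ref{t:mather}.

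Several ingredients are borrowed. The power law response of period doubling to noise goes back to \cite{CNR}. Counter machines \cite{Mi} were simulated by CRNs in \cite{SCWB}, using exact molecule counts. Our control equation is a degenerate variant of the realization of graphs by heteroclinic networks \cite{AP}.

\section{Period doubling as a stable memory}\label{s:reg}

\begin{definition}
An \emph{$\eta$-path} of a vector field $b$ is an absolutely continuous $p(\cdot)$ with $|\dot p-b(p)|\le\eta$ almost everywhere. When constructing paths, we \emph{push} a variable by adding a term of size $\eta$ to its equation. A \emph{kick} is a displacement of size $O(\eta)$. It can be realized by a $C\eta$-path in unit time.
\end{definition}

Let $\Z_2$ denote the $2$-adic integers. The solenoid $\Sol=(\R\times\Z_2)/\{(2\pi j,-j):j\in\Z\}$ carries the quotient of the metric $|t|+|x|_2$. For $s\in\Sol$ and $t\in\R$ we write $s+t$ for $s+(t,0)$.

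\begin{proposition}\label{p:reg}
There is a trigonometric polynomial vector field $f$ on $\T^3$, whose last coordinate obeys $\dot\theta=1$, and a Lipschitz map $h:\Sol\to\T^3$ with image $\Sigma$, such that each curve $t\mapsto h(s+t)$ is an orbit of $f$. For some $a_0\in(0,1)$, $C<\infty$ and all small $\eta$:
\begin{enumerate}
\item[(a)] $\dist(s,s')\le C|h(s)-h(s')|^{a_0}$.
\item[(b)] If $Y$ is an $\eta$-path of $f$ with $|Y(0)-h(s)|\le\eta$, and $\theta(t)$ is a lift of its last coordinate, then
$|Y(t)-h(s+\theta(t)-\theta(0))|\le C\eta^{a_0}$ for all $t\ge0$.
\item[(c)] For each $k$, from any point of a fixed neighborhood of $\Sigma$ one can get within $C2^{-k}$ of $\Sigma$ in time $C2^k\log(1/\eta)$, by following $f$ with at most $k$ kicks that do not change $\theta$.
\end{enumerate}
\end{proposition}

We use two known facts. First, the Feigenbaum function $g$ is an even, analytic, unimodal solution of $g(x)=\lambda^{-1}g(g(\lambda x))$, with $g(0)=1$, $\lambda=g(1)\approx-0.4$ and $g'(1)=1/\lambda$. It exchanges the disjoint intervals $[\lambda,\lambda^2]$ and $[g(\lambda),1]$, and $|g'|>1$ on the second. Between them lies a repelling fixed point $\bar x$, and every other point of $[\lambda,1]$ is eventually mapped into them \cite{La,CE}.

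Second, call a map $(x,y)\mapsto(F^1(x,y),x)$ H\'enon-like if $F^1$ is real, and is bounded and holomorphic on a suitable fixed complex neighborhood of $[\lambda,1]^2$. Near $F_*(x,y)=(g(x),x)$ there is a renormalization operator $\mathcal RF=\phi_F^{-1}\circ F^2\circ\phi_F$ on such maps. The coordinate change $\phi_F$ depends continuously on $F$, and $\phi_{F_*}(x,y)=(g^{-1}(\lambda x),\lambda y)$, with the positive branch of $g^{-1}$. The map $F_*$ is a hyperbolic fixed point of $\mathcal R$. Its local stable manifold has codimension one, and its unstable manifold is a curve of maps $(g_\mu(x),x)$. See \cite[\S\S 3--4]{CLM}, and \cite{CEK} for the original result in this direction.

\begin{proof}[Proof of Proposition \ref{p:reg}]
\emph{The flow.} Approximate a short arc of the unstable curve through $F_*$ by maps $(P_\mu(x)-\beta y,x)$, with polynomials $P_\mu$ and a small $\beta>0$. Each is the composition of the scaling $y\mapsto\beta y$, the shear $y\mapsto y-P_\mu(x)$ and a rotation by $\pi/2$. So it is the time $2\pi$ map of three polynomial vector fields, applied on successive thirds of the period. Replace the indicators of these thirds by bounded trigonometric polynomials in $\theta$ that are close to them in $L^1$. In the vector fields, replace $x,y$ by $\Lambda\sin(x/\Lambda),\Lambda\sin(y/\Lambda)$ with $\Lambda$ large. This gives trigonometric polynomial fields on a torus, whose return maps $(F^1,F^2)$ to $\theta=0$ approximate the given maps uniformly on bounded complex sets.

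In the coordinates $(F^2(x,y),y)$, which are close to $(x,y)$, these return maps are H\'enon-like. The ends of the approximating arc lie on opposite sides of the local stable manifold, so some member $F$ of the arc lies on it. Let $f$ be the corresponding field. All the maps $F_n=\mathcal R^nF$ are then as close to $F_*$ as we wish.

\emph{The pieces.} For small $\epsilon>0$, let $J=[\lambda-3\epsilon,1+\epsilon]$ and $B=J\times[\lambda-4\epsilon,1+2\epsilon]$. Put $\psi_n^0=\phi_{F_n}$ and $\psi^1_n=F_n\circ\psi_n^0$. The following properties hold for $F_*$ with room to spare, hence uniformly in $n$. The set $F_n(B)$ lies in the interior of $B$. The maps $\psi^0_n,\psi^1_n:B\to B$ have disjoint images and are $\frac12$-Lipschitz in the maximum norm. The map $\psi_n^0$ is a bi-Lipschitz embedding.

For $x=\sum x_j2^j\in\Z_2$, let $h(x)$ be the common point of the nested sets $\psi_0^{x_0}\circ\dots\circ\psi_{k-1}^{x_{k-1}}(B)$. Then $h$ is Lipschitz. Since $F_n\psi^0_n=\psi^1_n$ and $F_n\psi_n^1=\psi_n^0F_{n+1}$, we have $F(h(x))=h(x+1)$. We extend $h$ to $\Sol$ along the flow. It suffices to prove (a)--(c) for the return map, because an $\eta$-path yields a $C\eta$-pseudo-orbit of $F$.

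\emph{Proof of (a) and (b).} Suppose that an $\eta'$-pseudo-orbit $(p_j)$ of $F_n$ starts in $\psi_n^0(B)$, with $\eta'$ small. The properties above show inductively that $p_{2j}\in\psi_n^0(B)$ for all $j$, and that $(\psi^0_n)^{-1}(p_{2j})$ is a $C_0\eta'$-pseudo-orbit of $F_{n+1}$. Here $C_0\ge2$ does not depend on $n$.

Let $k$ be the largest integer with $C_0^k\le\eta^{-1/2}$, and consider an $\eta$-pseudo-orbit of $F$ starting at $h(x)$. By prefixing a piece of true orbit we may assume that $x\equiv0\pmod{2^k}$. We can then apply the preceding step $k$ times. At level $n$, the term of index $2j+e$ lies within $C_0^n\eta$ of the image under $\psi_n^e$ of the $j$-th term at level $n+1$. Hence
\[
 |p_j-h(x+j)|\le\sum_{n<k}C_0^n\eta+C2^{-k}\le C\eta^{a_0},
\]
which gives (b). Moreover $p_j\in\psi_0^0\circ\dots\circ\psi^0_{k-1}(B)$ whenever $2^k$ divides $x+j$, and this set contains $h(x')$ only if $2^k$ divides $x'$. Apply this to the pseudo-orbit that jumps once from $h(x)$ to a nearby point $h(x')$. It shows that $|h(x)-h(x')|\le\eta$ implies $x\equiv x'\pmod{2^k}$, which gives (a).

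\emph{Proof of (c).} Under $g$, every point of $J$ other than $\bar x$ enters the interior of $\lambda J$. One step later, the corresponding orbit of $F_*$ is in the interior of $\phi_{F_*}(B)$. Fix a small open interval $I\ni\bar x$ on whose closure $|g'|>1$. By compactness, every point of $B$ with first coordinate outside $I$ enters $\psi^0_n(B)$ within a bounded number of steps of $F_n$.

As long as two orbits of $F_n$ have first coordinates in $I$, a difference with $|\Delta y|\le|\Delta x|$ keeps this property and grows geometrically. So after at most one horizontal kick of size $\eta$, any point of $B$ enters $\psi_n^0(B)$ within $C\log(1/\eta)$ steps. Do this for $n=0,\dots,k-1$. A step of $F_n$ amounts to $2^n$ steps of $F$, and the maps $\psi^0_n$ only shrink the kicks. We end in $\psi_0^0\circ\dots\circ\psi^0_{k-1}(B)$, within $C2^{-k}$ of $h(0)$.
\end{proof}

From now on $|Y-Y'|$ denotes the Euclidean distance in $\T^3\subset\R^6$, scaled so that it is at most $1/2$ and orbits of $f$ have speed at most $1/100$. Its square is a trigonometric polynomial. Fix an integer $N\ge20/a_0$.

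\section{A polynomial counter machine}\label{s:mach}

The machine depends on integers $D\ge5$, $L\ge2$ and $M\ge N$, which are chosen in \eqref{e:par}. We write $a$ for positive exponents that depend \emph{only on $f$} and may decrease from line to line. Constants $C$ may depend on the whole machine.

\subsection{The program}

There are finitely many registers with values in $\Z_2$. Register $0$ always has value $0$. A program is a finite directed graph. An ordinary edge is idle, or increments one register, or tests two registers for equality. A \emph{$k$-run} is a directed walk, with the values updated along it, that traverses a test only when the two values agree modulo $2^k$. A run is never obliged to take an available test.

Using scratch registers $\rr,\rr'$ we get the following operations, whose results are correct modulo $2^k$ in every $k$-run.
\begin{itemize}
\item $\ry\leftarrow\rx$: increment $\ry$ in a loop whose exit is the test $\ry=\rx$.
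\item $\ry\leftarrow\ry+\rx$: set $\rr\leftarrow0$, then increment $\ry$ and $\rr$ until $\rr=\rx$.
\item $\ry\leftarrow\ry-\rx$: set $\rr\leftarrow\rx$ and $\rr'\leftarrow0$, increment both until $\rr=\ry$, then set $\ry\leftarrow\rr'$.
\item Multiplication by $\rx$: repeat an addition, counting the turns in $\rr$, until $\rr=\rx$.
\end{itemize}
To \emph{halve} $\rx$, set $\rr,\rr'\leftarrow0$ and repeat the following: offer an exit labeled $0$ through the test $\rr=\rx$; increment $\rr$; offer an exit labeled $1$ through the same test; increment $\rr$ and $\rr'$. On exit set $\rx\leftarrow\rr'$. The label is the parity of the old value, and one digit of precision is lost. Thus the first $k$ successive halvings return the first $k$ binary digits correctly.

The data are $D$ registers $\rx=(\rx_1,\dots,\rx_D)$. Put $Q=2^D$, and for $0\le b<Q$ let $\langle b\rangle\in\{0,1\}^D$ be its vector of binary digits, so that $b=\sum_i\langle b\rangle_i2^{i-1}$. Write $\rx=\sum_{j\ge0}\langle b_j\rangle2^j$ and set
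\begin{equation}\label{e:u}
 u(\rx)=\sum_{j\ge0}b_jQ^{-j-1},\qquad\text{so that}\qquad |u(\rx)-u(\ry)|\le\max_i|\rx_i-\ry_i|_2^{\,D}.
\end{equation}
The program also has three special elements, which do not change any value and get their meaning in Section \ref{s:field}. These are a \emph{launch edge}, a \emph{probe test} for each register, and \emph{tolls}. A toll consists of an idle entrance edge followed by a choice between two edges, \emph{pass} and \emph{refuse}, each followed by an idle edge. A \emph{cycle} begins and ends on a distinguished idle \emph{start edge}, and proceeds as follows.
\begin{enumerate}
\item[(P1)] Go to a vertex $q_*$ and leave it by the launch edge. Then traverse the probe tests of all registers. Before each probe test, an idle path offers a return to $q_*$.
\item[(P2)] Set $\rt\leftarrow1$. For $n=1,2,\dots$, set $\rt\leftarrow2\rt^L$ and enter a toll. On refusing, continue the loop. On passing, go to (P3) with the sign $(-1)^n$.
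\item[(P3)] For the sign $+$, set $\ry\leftarrow\rx$, $\rx'\leftarrow\rx$, $\rs\leftarrow1$ and repeat the following. Halve $\rt$, and stop if its parity was $1$. Otherwise halve all components of $\rx'$, obtaining parities $\langle b\rangle$. If $b<Q-1$, set $\ry\leftarrow\rx+(\langle b+1\rangle-\langle b\rangle)\rs$. If $b=Q-1$, set $\ry\leftarrow\ry+(\langle0\rangle-\langle b\rangle)\rs$. Then double $\rs$. As an exception, stop at once if the first digit read is $Q-1$. For the sign $-$, exchange the roles of $0$ and $Q-1$ and replace $b+1$ by $b-1$.
\item[(P4)] Set $\rx\leftarrow\ry$.
\item[(P5)] Set all registers other than $\rx$ to $0$.
\end{enumerate}
Only the sign and finitely many parities need to be remembered, so this is a finite graph $\Gamma$. We insert idle edges between the stages, and wherever needed to ensure that the undirected graph has no loops, multiple edges or triangles. At the $n$-th toll of a $k$-run,
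\[
 \rt\equiv2^{K_n}\pmod{2^k},\qquad K_0=0,\quad K_n=LK_{n-1}+1 .
\]

\begin{lemma}\label{l:prog}
(a) If a $k$-run of one cycle passes the $n$-th toll and changes the data from $\rx$ to $\rx^*$, then
\[
 |u(\rx^*)-u(\rx)-\iota(-1)^nQ^{-K_n}|\le3Q^{-k},
\]
where $\iota=0$ in the exceptional case of (P3) and $\iota=1$ otherwise.

(b) From any vertex outside the tolls and any values, the start edge is reached by a $k$-run of at most $C8^k$ edges which passes a toll only when $\rt\equiv0\pmod{2^k}$.
\end{lemma}

\begin{proof}
(a) The exceptional case is clear, and by symmetry we take the sign $+$. Let $\rx^{(j)}$ be obtained by adding one to the base $Q$ numeral $b_0\dots b_{j-1}$ and keeping the later digits, so that $u(\rx^{(j)})=u(\rx)+Q^{-j}$. By induction, $\ry\equiv\rx^{(j)}\pmod{2^k}$ after $j\le k$ turns of (P3). If $K_n<k$, there are exactly $K_n$ turns. Otherwise there are at least $k$. After $k$ turns $\rs\equiv0$, so $\ry$ stays congruent to $\rx$ or to $\rx^{(k)}$. In both cases \eqref{e:u} gives the claim.

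(b) Each counting loop can be left within $2^{k+1}$ turns, and such loops are nested at most two deep. In (P2) we have $\rt\equiv0$ after at most $k$ turns. In (P3), if $\rt\equiv0$ we let the next halving return $2^{k-1}$, so that (P3) ends within $k+2$ turns.
\end{proof}

\subsection{The vector field}\label{s:field}

The state $p$ of the machine consists of a \emph{control} $\chi=(\chi_q)$ with one real coordinate for each vertex of $\Gamma$, a point $Y_i\in\T^3$ for each register, a \emph{probe} $Z\in\T^3$, and a real variable $z$. Each edge $q\to r$ has a \emph{guard} $G_{qr}$, given by
\[
\begin{array}{ll@{\qquad}ll}
\text{idle or increment:}&0,&\text{test of registers $i,j$:}&|Y_i-Y_j|^{2N},\\
\text{launch:}&|Z-h(0)|^{2N},&\text{probe test of register $i$:}&|Z-Y_i|^{2N},\\
\text{pass:}&(1-z)^2/9,&\text{refuse:}&(1+z)^2/9.
\end{array}
\]
All guards lie in $[0,1]$ when $|z|\le2$. Call the endpoints of pass and refuse edges \emph{active}, and let $\alpha(\chi)=2\sum_{q\text{ active}}\chi_q-1$. Choose a complex polynomial $H$ with $|1+\zeta(1-\zeta)H(\zeta)-e^{2\pi\mathrm i\zeta}|\le1/10$ on $[0,1]$. Let $w_i(\chi)=1+\sum\chi_q\chi_rH(\chi_r)$, the sum being over the edges $q\to r$ that increment register $i$. Write $q\nsim r$ for distinct vertices not joined by an edge. The vector field $b$ of the machine is
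\begin{align}
 \dot\chi_q&=-\chi_q\sum_{r\nsim q}\chi_r^2+\chi_q^4\Big(1-\sum_r\chi_r\Big)+\sum_{r\to q}J_{rq}-\sum_{q\to r}J_{qr},
 \qquad J_{qr}=\varepsilon\chi_q^3\chi_r^3(\chi_r-\varepsilon G_{qr}),\label{e:chi}\\
 \dot Y_i&=\Big[1+\tfrac12\operatorname{Im}\big(w_i(\chi)e^{\mathrm i(\theta_0-\theta_i)}\big)\Big]f(Y_i),
 \qquad\qquad \dot Z=(1-\chi_{q_*})^4f(Z),\label{e:Y}\\
 \dot z&=\alpha(\chi)z-z^3-(1-z^2)\,|Y_\rt-Y_0|^{2M}.\label{e:z}
\end{align}
Here $\theta_i$ is the last coordinate of $Y_i$, and $\varepsilon>0$ is small, depending on $\Gamma$. We identify the vertices with the unit vectors, and $\Gamma$ with the union of the segments joining adjacent ones. The line through an edge $q\to r$ is invariant. On it the coordinate $\zeta=\chi_r$ obeys
\begin{equation}\label{e:edge}
 \dot\zeta=\varepsilon\zeta^3(1-\zeta)^3(\zeta-\varepsilon G_{qr}).
\end{equation}

\subsection{Perturbed paths execute the program}

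In the next two lemmas $\kappa>0$ is arbitrary but fixed, and $\delta,\eta$ are small. There is no restriction on the duration of the paths.

\begin{lemma}\label{l:ctl}
Let the guards be arbitrary measurable functions of time with values in $[0,1]$, and put $\rho=\eta^{1/15}$.

(a) Let $\chi$ be an $\eta$-path of \eqref{e:chi} starting within $C\eta^{1/3}$ of $\Gamma$. Then it stays within $C\rho$ of $\Gamma$, and the edges whose midpoints it crosses form a directed walk. Between two of these edges it spends a time interval of length at least $\rho^{-2}/C$ within $C\rho$ of their common vertex. For each edge traversed from its tail, there is a time at which its guard is at most $C\rho$, and from which $\zeta\ge\rho$ until the edge has been traversed.

(b) Let $\chi$ start within $\delta$ of the midpoint of an idle edge, and solve \eqref{e:chi} with error at most $\eta+\delta e^{-\kappa t}$. Then it follows this edge to within $C\eta^{1/3}$ of its head. By that time the error is at most $2\eta$, so that (a) applies afterwards.
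\end{lemma}

\begin{proof}
(a) Let $R=\max_{q\nsim r}\min(|\chi_q|,|\chi_r|)$ and $S=1-\sum_q\chi_q$. As there are no triangles, all coordinates exceeding $R$ in modulus belong to one edge. So $\chi$ is within $C(R+|S|)$ of the line through that edge. When $|\chi_q|\le\varepsilon$, all terms of \eqref{e:chi} but the first are $O(\varepsilon|\chi_q|^3)$, with a constant depending only on $\Gamma$. Near $\Gamma$ we therefore have
\begin{equation}\label{e:RS}
 \dot R\le-\tfrac12R^3+\eta,\qquad \tfrac{d}{dt}|S|\le-\tfrac1{20}|S|+C(R+\eta).
\end{equation}
Hence $R+|S|\le C\rho^5$, and \eqref{e:edge} holds with error $O(\rho^5)$.

At $\zeta=-\rho$ and $\zeta=1+\rho$, the right side of \eqref{e:edge} points towards the edge and has size at least $\rho^4/C$. It is at least $\rho^4/C$ on $[2\varepsilon,1-\rho]$, and on all of $[\rho,1-\rho]$ if the guard is zero. This proves the first assertion. The passage of $1-\zeta$ from $2\rho$ to $\rho$ takes time at least $\rho^{-2}/C$, and no other edge is entered meanwhile because $R\ll\rho$. Finally, after its last visit to $\rho$ before crossing the midpoint, $\zeta$ rises to $2\rho$. This is impossible if $\varepsilon G_{qr}\ge3\rho$ throughout the rise.

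(b) Let $w$ be the coordinate of the tail of the edge, let $\tilde R\ge R$ be the largest modulus of a coordinate off the edge, and let $e(t)=\eta+\delta e^{-\kappa t}$. By \eqref{e:RS}, $|S|\le\varepsilon^2$ throughout. Each vertex off the edge is non-adjacent to one of its ends. So, as long as $\tilde R\le\varepsilon w$,
\[
 \dot{\tilde R}\le-\tfrac13\tilde Rw^2+e,\qquad -2\varepsilon w^3-e\le\dot w\le-\tfrac1{30}\varepsilon w^3+e .
\]
Until $w$ falls to a large multiple of $\eta^{1/3}$, these inequalities give $w\asymp(1+t)^{-1/2}$ and $e\ll\varepsilon w^3$, and they preserve $\tilde R\le\varepsilon w$. That level is reached at a time of order $\eta^{-2/3}$. At that time $e\le2\eta$, and the second inequality of \eqref{e:RS} gives $|S|\le C\eta^{1/3}$.
\end{proof}

Let $\OO_\delta$ be the open set of states for which, for all registers $i$,
\[
 \dist(\chi,\Gamma)<\delta,\quad \dist(Y_i,\Sigma)<\delta,\quad |z|<\tfrac32+\delta,\quad
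 |\theta_i-\theta_0-\arg w_i(\chi)|<\tfrac14+\delta\pmod{2\pi}.
\]
The probe is unrestricted. For small $\delta$,
\begin{equation}\label{e:inv}
 \text{every $\delta$-path starting in $\OO_\delta$ stays in $\OO_{C\delta^a}$.}
\end{equation}
For $\chi$ this is Lemma \ref{l:ctl}(a). For $Y_i$ it is Proposition \ref{p:reg}(b) after a bounded time change. For $z$ it holds because \eqref{e:z} points inwards when $\frac32\le|z|\le2$. Finally, $\varphi=\theta_i-\theta_0-\arg w_i$ obeys $\dot\varphi=-\frac12|w_i|\sin\varphi+O(\varepsilon)$, since $|\dot\chi|\le3\varepsilon$ near $\Gamma$. This last equation also shows that the lift of $\theta_i-\theta_0$ gains one full turn for each traversed edge that increments register $i$, and no other turns.

\begin{definition}
A \emph{start state of accuracy $\delta$} is a state in $\OO_\delta$ whose control is within $\delta$ of the midpoint of the start edge. Let $h(s_i)$ be a point of $\Sigma$ nearest to $Y_i$, chosen by a fixed rule. The \emph{value} of register $i$ is the unique $x\in\Z_2$ with $s_i-s_0=(t,x)$ and $|t|<1$. We write $u(p)$ for the number \eqref{e:u} formed from the values of the data. A path \emph{completes a cycle} when its control, having left the start edge, returns to its midpoint.
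\end{definition}

\begin{lemma}\label{l:cycle}
Let $p(0)$ be a start state of accuracy $\delta$, and let $|\dot p-b(p)|\le\eta+\delta e^{-\kappa t}$. Suppose that $p$ passes the $n$-th toll and completes its cycle at time $T$. Then $p(T)$ is a start state of accuracy $C\eta^a$, and
\begin{equation}\label{e:cycle}
 |u(p(T))-u(p(0))-\iota(-1)^nQ^{-K_n}|\le C(\delta+\eta)^{aD},\qquad 2^{-K_n}\le C\eta^{a/M}.
\end{equation}
Here $\iota\in\{0,1\}$. We have $\iota=1$ if $n$ is even and $u(p(0))\le0.9$, or if $n$ is odd and $u(p(0))\ge0.1$. These statements persist if $p(T)$ is displaced by $O(\eta)$. Moreover, from the time when $\zeta=\rho$ on the entrance edge of the $j$-th toll until that toll is left,
\begin{equation}\label{e:open}
 |Y_\rt-Y_0|\le C(2^{-K_j}+\eta^a).
\end{equation}
\end{lemma}

The final accuracy does not involve $\delta$. This is the purpose of the probe. Without it, the registers could remain for many cycles on an unstable periodic orbit of $f$, and one fluctuation would spoil all of these cycles.

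\begin{proof}
By Lemma \ref{l:ctl}(b), from the head of the start edge onwards we have a $2\eta$-path to which Lemma \ref{l:ctl}(a) applies. Consider the last launch. At some time on the launch edge $|Z-h(0)|\le C\rho^{1/2N}$. From then until the end of (P1), the factor $(1-\chi_{q_*})^4$ is at least $\rho^4/2$. On its own clock, $Z$ is thus a $4\eta\rho^{-4}$-path of $f$. By Proposition \ref{p:reg}(b) it stays within $C\eta^a$ of $\Sigma$.

At some time during its probe test, $Y_i$ is therefore within $C\eta^a$ of $\Sigma$. By Proposition \ref{p:reg}(b) again, there is $s_i'\in\Sol$ such that at all later times
\begin{equation}\label{e:track}
 |Y_i(t)-h(s_i'(t))|\le C\eta^a,\qquad s_i'(t)=s_i'+\theta_i(t)-\theta_i(0).
\end{equation}
The same bound holds from time $0$ with $s_i$ and $\delta+\eta$ in place of $s'_i$ and $\eta$. So $\dist(s_i,s_i')\le C(\delta+\eta)^a$ by Proposition \ref{p:reg}(a). By \eqref{e:u}, computing the initial values from the $s'_i$ instead of the $s_i$ changes $u$ by at most $C(\delta+\eta)^{aD}$.

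After (P1), read the values off $s_i'(t)-s_0'(t)$. They change exactly as the increment edges prescribe, since $(2\pi,x)=(0,x+1)$ in $\Sol$. When a test of registers $i,j$ is traversed, $|Y_i-Y_j|\le C\rho^{1/2N}$ at some time. By \eqref{e:track} and Proposition \ref{p:reg}(a), the two values then agree modulo $2^k$, for one $k$ with $2^{-k}\le C\eta^a$. So the walk is a $k$-run. Lemma \ref{l:prog}(a) and \eqref{e:track} give the first bound of \eqref{e:cycle}, the final accuracy, and the assertions on $\iota$ and on displacements.

During the long stay at the vertex before a toll, $w_\rt=1+O(\rho)$. Hence $\theta_\rt-\theta_0$ relaxes to within $C\rho$ of a multiple of $2\pi$, and remains there during the toll. Since $\rt\equiv2^{K_j}\pmod{2^k}$, \eqref{e:open} follows from \eqref{e:track}.

Finally, suppose that $|Y_\rt-Y_0|^{2M}\ge8\eta$ throughout the $n$-th toll and the stay preceding it. During that stay $\alpha\le-\frac12$, so \eqref{e:z} makes $z$ negative within time $C\log(1/\eta)$. It stays negative, because $\dot z<0$ at $z=0$. The guard of the pass edge is then at least $1/9$, which contradicts Lemma \ref{l:ctl}(a). So $|Y_\rt-Y_0|\le C\eta^{1/2M}$ at some time. By \eqref{e:track} and Proposition \ref{p:reg}(a), this gives the second bound of \eqref{e:cycle}.
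\end{proof}

We now fix $a\in(0,1)$ for which Lemma \ref{l:cycle} holds. It does not depend on $D,L,M$, so we may choose these integers with
\begin{equation}\label{e:par}
 M\ge\max(N,40/a^2),\qquad L\ge40/a,\qquad D\ge2M/a^2 .
\end{equation}

\subsection{Every cycle can be completed cheaply}

\begin{lemma}\label{l:end}
There is $\delta_1>0$ such that, for all small $\eta$, from every state of $\OO_{\delta_1}$ there is a $C\eta$-path of duration at most $\eta^{-3/2}$ which reaches the start edge, performs a full cycle ending in a start state of accuracy $o(1)$, and continues to the head of the start edge. The $o(1)$ is uniform as $\eta\to0$.
\end{lemma}

\begin{proof}
By \eqref{e:inv}, the paths below stay in $\OO_{C\delta_1^a}$.

\emph{Step 1: bringing the control to a vertex.} Follow $b$ for time $1/\eta$. By \eqref{e:RS}, all coordinates of $\chi$ off some edge are then at most $\eta^{1/2}$ in modulus. Push them to $0$, where they remain. Now $S$ decays exponentially, and a kick removes what is left of it after time $C\log(1/\eta)$. The control is on the line through an edge. If it is beyond an end of the edge, push it to that end. If $\zeta\ge\frac12$ or the edge is unguarded, push it to the head. If $0\le\zeta\le\eta^{1/3}$ on a guarded edge, the drift is at most $\varepsilon\eta$, and we push it to the tail. Each push takes time $O(1/\eta)$.

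There remains a guarded edge with $\zeta\in[\eta^{1/3},\frac12]$. Use the clock $r=t$, except on the launch edge, where we use the clock of the probe, $dr=\zeta^4dt$. The guard is then a function $G(r)$ that does not depend on $\zeta(\cdot)$, and \eqref{e:edge} reads
\[
 \frac d{dr}\Xi(\zeta)=\varepsilon(\zeta-\varepsilon G(r)),\qquad
 \Xi'(\zeta)=\frac{1}{\zeta^3(1-\zeta)^3}\quad\text{or}\quad\Xi'(\zeta)=\frac{\zeta}{(1-\zeta)^3}.
\]
For two solutions in $[\eta^{1/3},\frac12]$, the difference of their values of $\Xi$ grows exponentially in $r$. The rate is at least $\eta/C$ in the first case and $1/C$ in the second. So, with or without one kick, $\zeta$ leaves this interval within time $C\eta^{-4/3}\log(1/\eta)$.

\emph{Step 2: restoring the registers.} Let $k$ be the least integer with $2^k\ge\eta^{-1/20}$. Keep the control at its vertex, and apply Proposition \ref{p:reg}(c) to each register. From now on the registers are not perturbed. By Proposition \ref{p:reg}(b), they obey \eqref{e:track} with error $C2^{-a_0k}$, and so have values. At each vertex we wait a time $C\log(1/\eta)$, until all $\theta_i-\theta_0$ are within $\eta$ of multiples of $2\pi$. Registers whose values agree modulo $2^k$ then satisfy $|Y_i-Y_j|^{2N}\le C\eta^2$, by the choice of $N$.

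\emph{Step 3: following a run.} An edge whose guard stays below $\eta$ is traversed in time $2/\eta$ by pushing $\zeta$. This takes care of the ordinary edges of any $k$-run.

If we start within (P1), we first return to $q_*$. There the probe is at rest. Push it to $h(0)$, and then push $\zeta$ along the launch edge, whose guard satisfies $G\le r/100$. As long as $\varepsilon G\le\zeta/2$ and $\zeta\le2\varepsilon$, we have $\dot\zeta\ge\varepsilon\zeta^4/4$. Hence $r\le4\zeta/\varepsilon$ and $\varepsilon G\le\zeta/25$. So the drift never opposes the push. Before each probe test, push $Z$ along its own orbit until it matches $Y_i$ to within $C2^{-a_0k}$. This takes time $O(2^k/\eta)$.

A toll can always be refused, by pushing $z$ downwards before and on the entrance edge. If $\rt\equiv0\pmod{2^k}$, the last term of \eqref{e:z} is $O(\eta^2)$, and the toll can be passed by pushing $z$ upwards. In both cases we wait at the branching vertex until $|z|\ge\frac34$ and stop pushing. There $\dot z=(1-z^2)(z-|Y_\rt-Y_0|^{2M})$, so $z$ converges exponentially to $\pm1$ and the desired guard falls below $\eta$. If Step 1 ended at a branching vertex, note that two solutions of this equation separate exponentially in the variable $\operatorname{artanh}z$ while $|z|\le\frac34$. So one of the two exits becomes available after at most one kick.

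By Lemma \ref{l:prog}(b), used twice, we need at most $C8^k$ edges. The total time is at most $C\eta^{-4/3}\log(1/\eta)+C8^k/\eta\le\eta^{-3/2}$.
\end{proof}

Substitute $\chi_q=\tan(\vartheta_q/2)$ and $z=\tan(\vartheta/2)$, and multiply $b$ by a high power $\mu$ of $(1+\cos\vartheta)\prod_q(1+\cos\vartheta_q)$. The result is a trigonometric polynomial vector field $\hat b=\mu b$ on a torus $\T^\ell$. The factor $\mu$ is bounded away from zero on the sets $\OO_\delta$.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

\subsection{Realization by a reversible network}

Let $d=2\ell+1$. Choose complex affine coordinates $\omega_1,\dots,\omega_\ell$ on the hyperplane $\sum x_i=1$ such that the torus $\mathcal T=\{|\omega_j|=1\text{ for all }j\}$ lies in $(0,\infty)^d$. Extend $\hat b$ to the polynomial field $\dot\omega_j=\mathrm i\omega_j\hat b_j(\omega)+\omega_j(1-|\omega_j|^2)$ on the hyperplane. For $x\in\R_+^d$ put
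\[
 \xi=(\xi_0,\dots,\xi_d)=\frac{(1,x)}{1+\|x\|_1},
\]
which is a point of the standard simplex. On the hyperplane $x_i=2\xi_i$, so the extended field can be written as $\dot x_i=P_i(\xi)$, with polynomials $P_i$ of sum zero.

Let $\Pi(\xi)\ge0$ be a polynomial whose zero set in the closed simplex is the image of $\mathcal T$. Multiplying $\Pi$ by a constant, we arrange that $P_i+\Pi>0$ on the boundary of the simplex. Fix a large $A_0$ with $A_0\xi_i+P_i+\Pi>0$ on the whole simplex. For a polynomial $A(\xi)\ge A_0$, to be chosen below, consider the birth and death rates
\begin{equation}\label{e:rates}
 \beta_i=2A(\xi)\xi_i+P_i(\xi)+\Pi(\xi)\qquad\text{and}\qquad A(\xi)\,x_i .
\end{equation}

P\'olya's theorem \cite[\S2.24]{HLP} states that a form which is positive on the closed simplex has only positive coefficients after multiplication by any high enough power of $\sum\xi_i$. Hence, for large $m_0$,
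\[
 (1+\|x\|_1)^{m_0}\beta_i=\sum_{\|y\|_1\le m_0}k^+_{y,i}\,x^y,\qquad
 (1+\|x\|_1)^{m_0}A=\sum_{\|y\|_1\le m_0}k^-_y\,x^y,
\]
with all coefficients positive. Our network is \eqref{e:net}, with rate constant $k^+_{y,i}$ for $y\rightharpoonup y+e_i$ and $k^-_y$ for its reverse.

A point $x$ near $\mathcal T$ is \emph{projected} to $\mathcal T$ by taking the arguments of $\omega_j(x/\|x\|_1)$. We extend the notions of $\OO_\delta$, start state and $u$ to such points through this projection, requiring also that $\dist(x,\mathcal T)<\delta$. Let $\delta(x)$ be the infimum of the accuracies of a start state $x$.

We now divide all jump rates by $\tilde\mu(x)(1+\|x\|_1)^{m_0}$. Here $\tilde\mu$ is smooth, bounded above and away from zero, and equal to the value of $\mu$ at the projection on all sets $\OO_\delta$ that we use. This time change multiplies the stationary weights and the holding times by a factor that is bounded below, and is bounded above on compact sets. So it suffices to prove Theorem \ref{t:main} for the time-changed chain $X$. Its rates are $v(\beta_i+O(1/v))/\tilde\mu$ and $vx_i(A+O(1/v))/\tilde\mu$, and its limiting drift is
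\[
 \Psi_i(x)=\frac1{\tilde\mu}\Big[Ax_i\,\frac{1-\|x\|_1}{1+\|x\|_1}+P_i+\Pi\Big].
\]
The chain is irreducible. For $\|x\|_1\ge2$ the drift of $\|x\|_1$ is at most $-c\|x\|_1$, so it is positive recurrent.

On $\mathcal T\cap\OO_\delta$ we have $\Psi=b$. The quantities $\|x\|_1-1$ and $|\omega_j(x/\|x\|_1)|-1$ obey a triangular stable linear system, up to quadratic terms. The term containing $A$ is radial and does not affect the projection. So $\mathcal T$ attracts nearby orbits at an exponential rate $\kappa>0$, uniformly over $A\ge A_0$. By \eqref{e:inv} there is $\delta_2>0$, independent of $A$, with the following property. From any point of $\OO_{\delta_2}$, following $\Psi$ for time $C\log(1/\eta)$ and applying one kick leads to $\mathcal T\cap\OO_{\delta_1}$, where Lemma \ref{l:end} applies.

By the Weierstrass theorem, we may choose $A\ge A_0$ within distance $1$ of the constant $A_0+1$ in $C^1(\OO_{\delta_2/2})$, and with $A\ge A_1$ outside $\OO_{\delta_2}$. The large constant $A_1$ is fixed in Lemma \ref{l:round}. It makes any unwanted attractors shallow.

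\subsection{Rounds and their noise}

We need two standard estimates, valid on compact subsets of $(0,\infty)^d$. The exponential martingale inequality gives, for $v^{-1/2}\le r\le1$ and the process stopped on leaving the set,
\begin{equation}\label{e:up}
 \Prob\Big[\sup_{t\le1}\Big|X_t-X_0-\int_0^t\Psi(X_s)ds\Big|>r\Big]\le Ce^{-cvr^2}.
\end{equation}
On $\OO_{\delta_2/2}$ the constant $c$ does not depend on $A_1$.

Next, let $x(\cdot)$ be the orbit of $\Psi$ from $X_0$, and let $|x'-x(1)|\le\eta$, where $\eta\ge v^{-1/2}$ is small. Then
\begin{equation}\label{e:low}
 \Prob\Big[|X_1-x'|\le Cv^{-1/2},\ \sup_{t\le1}|X_t-x(t)|\le C\eta\Big]\ge e^{-Cv\eta^2}.
\end{equation}
Indeed, $x(t)+t(x'-x(1))$ solves the limiting equation after the birth rates are changed by $O(\eta)$. This change has relative entropy $O(v\eta^2)$. Under the new law the event has probability at least $1/2$, by the inequalities of Doob and Gronwall, and \eqref{e:low} follows from the entropy inequality. Iterating \eqref{e:low} with $\eta\asymp v^{-1/3}$, we find that
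\begin{equation}\label{e:follow}
 \text{from $\OO_{\delta_2}$, $X$ follows the path of Lemma \ref{l:end} with probability at least }e^{-Cv^{5/6}}.
\end{equation}
This takes time $O(v^{1/2})$.

Let $X_0$ be a start state with $\delta(X_0)\le\delta_0$, and put
\[
 W_t=\int_0^te^{-(t-s)}\big(dX_s-\Psi(X_s)ds\big).
\]
The path $X-W$ is absolutely continuous, with derivative $\Psi(X)+W$. As long as $|W|\le\eta$, its distance from $\mathcal T$ is at most $C(\eta+\delta(X_0)e^{-\kappa t})$, and its projection solves $\dot p=b(p)$ with an error of the same form.

A \emph{round} is \emph{successful} if $p$ completes a cycle before $|W|$ exceeds $\eta_0$, and it then ends at that time. Otherwise it \emph{fails}, and it ends when $X$ next visits a start state with $\delta(\cdot)\le\delta_0$. The \emph{noise} $\eta$ of a round is $\sup|W|$ in case of success and $\eta_0$ in case of failure. We restart $W$ in each round, so the states at which rounds begin form a finite Markov chain.

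Choose $\delta_0$ and then $\eta_0$ small, independently of $A_1$. By \eqref{e:inv} and Lemma \ref{l:cycle}, $X$ then stays in $\OO_{\delta_2/2}$ until success or failure. A successful round lasts at least one unit of time, ends with $\delta(\cdot)\le\delta_0$, and changes $u$ by at most $0.05$. Put $r_v=v^{-1/20}$.

\begin{lemma}\label{l:round}
There is $c_0>0$ such that, for $A_1$ large enough and all large $v$, the duration $T$ and the noise $\eta$ of a round satisfy, uniformly in its initial state,
\[
 \Prob[\eta\ge r]\le e^{-c_0vr^2}\ \ (r_v\le r\le\eta_0),\qquad
 \E T\le e^{v^{7/8}},\qquad \E[T;\text{failure}]\le e^{-c_0\eta_0^2v/2}.
\]
\end{lemma}

\begin{proof}
Let $T_0$ be the time of success or failure. By \eqref{e:follow} and the Markov property, $\Prob[T_0>je^{v^{6/7}}]\le2^{-j}$ for all integers $j\ge1$. Taking $j=\lceil v^2\rceil$ and summing \eqref{e:up} over unit intervals gives
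\[
 \Prob[\eta\ge r]\le2^{-v^2}+Cv^2e^{v^{6/7}}e^{-c'vr^2}.
\]
Since $vr_v^2=v^{9/10}$, the first bound follows, with $c_0$ independent of $A_1$. The other two follow once the mean time from a failure to the end of the round is at most $e^{c_0\eta_0^2v/4}$. By \eqref{e:follow} and the inward drift of $\|x\|_1$, it suffices to show the following. Given $\gamma>0$, if $A_1$ is large then from every state with $\|x\|_1\le2$ the chain enters $\OO_{\delta_2}$ in bounded time with probability at least $e^{-\gamma v}$.

Since $\beta_i\ge A\xi_i$, the next jump is a birth of species $i$ with probability at least $cx_i$, for $c$ independent of $A_1$. This probability is also bounded below when $x_i=0$. So we can force $\lceil\sigma v\rceil$ births of each species with probability at least $e^{-C\sigma\log(1/\sigma)v}$. Fix $\sigma$ so small that this exceeds $e^{-\gamma v/3}$. We are now in a fixed compact subset of $(0,\infty)^d$.

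Outside $\OO_{\delta_2}$, multiply the rates by $\tilde\mu/A$, which does not affect hitting probabilities. The birth and death rates become $2\xi_i+O(1/A_1)$ and $x_i$, and the drift becomes $x(1-\|x\|_1)/(1+\|x\|_1)+O(1/A_1)$. Consider the path that follows this radial flow until $|\|x\|_1-1|\le1/A_1$, and then moves at speed $1/A_1$ along a segment to a point of $\mathcal T\cap\OO_{\delta_2}$. It has duration $O(A_1)$. Up to the entrance into $\OO_{\delta_2}$, it becomes the typical path after the birth rates are changed by $O(1/A_1)$. The relative entropy of this change is at most $C(\sigma)v/A_1$. For large $A_1$, the entropy inequality gives the claim.
\end{proof}

\subsection{The volume selects a toll}

From now on $v=v_n:=2^{MK_n}$, with $n$ large. By \eqref{e:par},
\begin{equation}\label{e:rv}
 r_v^{a}\le r_v^{a^2}\le2^{-2K_n}.
\end{equation}
Suppose that a round with $\eta\le r_v$ passes the $j$-th toll. Then \eqref{e:cycle} gives $K_j\ge aK_n/20-C$, whereas $K_{n-1}\le aK_n/40$. Hence $j\ge n$. The next lemma is the only estimate that we need beyond exponential accuracy.

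\begin{lemma}\label{l:toll}
There is $p_0>0$ such that, for all large $n$ and uniformly in its initial state, a round has $\eta\le r_v$ and passes the $n$-th toll with probability at least $p_0$.
\end{lemma}

\begin{proof}
The event $\{\eta\le r_v\}$ has probability $1-o(1)$, and on it the round reaches the $n$-th toll. Count time from the moment when $\zeta=1/\log v$ on its entrance edge. Let $T\asymp\log^3v$ be the integer part of the time that \eqref{e:edge} needs to get from there to $\zeta=1/4$.

As long as $|W|\le r_v$, equation \eqref{e:edge} holds with error $O(r_v^{1/3})$. So $\alpha(\chi)\le-\frac13$ on $[0,T]$, and $\alpha(\chi)\ge\frac12$ from time $T+C$ until an exit has been chosen. By \eqref{e:open} and \eqref{e:rv}, the last term of \eqref{e:z} is $O(v^{-2})$.

Let $m_j$ be the largest distance, during $[j,j+1]$, between $X$ and the orbit of $\Psi$ started at $X_j$. Let $z_j$ be the $z$-coordinate of $X_j$, and let $\Delta_j=\dist(X_j,\mathcal T)$. For $i<j$,
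\[
 \Delta_j\le Ce^{-\kappa(j-i)}\Delta_i+C\sum_{i\le l<j}e^{-\kappa(j-l)}m_l,\qquad
 z_{j+1}=\Lambda_jz_j+O(\Delta_j+m_j+v^{-2}).
\]
Here $\Lambda_j=\exp\int_j^{j+1}(\alpha-z^2)dt$, computed along that orbit, is bounded above and away from zero. Moreover $\Lambda_j\le e^{-1/4}$ for $j<T$, and $\Lambda_j\ge e^{1/4}$ for $j\ge T+C$ as long as $|z_j|\le1/10$.

Call $j$ \emph{quiet} if $m_j\le C_1(1+|j-T|)v^{-1/2}$. By \eqref{e:up} we can fix $C_1$ so that all $j<T$ are quiet with conditional probability at least $1/2$, and likewise all $j$ with $T<j\le T+\log^2v$. On the first of these events, $|z_T|+\Delta_T\le Cv^{-1/2}$. Let $C_2$ be a large constant. By \eqref{e:low}, with probability bounded below, $X_{T+1}$ then lies within $Cv^{-1/2}$ of a point of $\mathcal T$ at which $z=C_2v^{-1/2}$. This last $C$ does not depend on $C_2$.

On the second event, the errors in the recursion for $z_j$, divided by the products of the $\Lambda_j$, have sum at most $Cv^{-1/2}$. So if $C_2$ is large, $z_j$ stays positive and exceeds $1/10$ within $O(\log v)$ steps. On $\{\eta\le r_v\}$, $z$ then remains positive until an exit is chosen. By Lemma \ref{l:ctl}(a) the refuse edge cannot be traversed.
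\end{proof}

\subsection{Conclusion of the proof}

Consider all start states with $\delta(\cdot)\le\delta_0$ and $u\ge0.7$, and all $C\eta_0$-paths of $\Psi$ from them, up to the completion of a cycle. Let $\K_+$ be the closed $\eta_0$-neighborhood of the union of these paths. A round starting with $u\ge0.7$ stays in $\K_+$ until it succeeds or fails. Define $\K_-$ in the same way with $u\le0.3$.

These compact sets are disjoint. Indeed, the parity of $\rx_D$ is the leading binary digit of $u(\rx)$, and a cycle changes $u$ by at most $0.05$. So on $\K_+$ the register $\rx_D$ is odd outside (P4), and $\ry_D$ is odd during (P4) and on the idle edges next to it. On $\K_-$ they are even in the same places. Odd and even values correspond to disjoint compact sets of pairs $(Y_i,Y_0)$.

Let $n$ be even. For a start state $x$ put
\[
 U(x)=u(x)-C_3\,\delta(x)^{aD}.
\]
We choose $C_3$ so large that this correction absorbs the contribution of $\delta$ to \eqref{e:cycle}. The constant $C_3$ does not depend on $\delta_0$, so we may assume $u-U\le0.05$. By Lemma \ref{l:cycle}, the increment of $U$ over a successful round that passes the $j$-th toll satisfies
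\[
 \Delta U\ge\iota(-1)^jQ^{-K_j}-C\eta^{a^2D},\qquad Q^{-K_j}\le C\eta^{aD/M}.
\]
By \eqref{e:par}, it follows that $\Delta U\ge-C_4\eta^2$. After enlarging $C_4$ this also holds for failed rounds. Let $\nu=c_0v/(2C_4)$. Lemma \ref{l:round} gives
\[
 \E\big[e^{-\nu\Delta U};\,\eta>r_v\big]\le2e^{-c_0v^{9/10}/2}.
\]

On $\{\eta\le r_v\}$ we have $j\ge n$. Since $n$ is even and $K_{n+1}\ge2K_n$, \eqref{e:rv} gives $\Delta U\ge-CQ^{-2K_n}$ there. If the round starts with $u\le0.9$, then $\Delta U\ge\frac12Q^{-K_n}$ on the event of Lemma \ref{l:toll}. Note that $Q^{-K_n}=v^{-D/M}$ and $\nu Q^{-K_n}\to0$. For $u\le0.9$ we obtain
\[
 \E e^{-\nu\Delta U}\le1-\tfrac13p_0\nu Q^{-K_n}+C\nu Q^{-2K_n}+2e^{-c_0v^{9/10}/2}\le1-v^{-D},
\]
and in all cases $\E e^{-\nu\Delta U}\le2$. So the values $U_j$ at the beginnings of successive rounds satisfy
\begin{equation}\label{e:drift}
 \E\big[e^{-\nu U_{j+1}}\,\big|\,\text{past}\big]\le(1-v^{-D})e^{-\nu U_j}+2e^{-0.85\nu}\,\mathbf 1_{\{U_j>0.85\}}.
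\end{equation}
For odd $n$, the same holds with $1-u$ in place of $u$.

\emph{Proof of (a).} Let $n$ be even, and let $\varpi$ be a stationary law of the chain of initial states of rounds. By \eqref{e:drift}, $\int e^{-\nu U}d\varpi\le2v^De^{-0.85\nu}$. Hence $\varpi(u<0.7)\le2v^De^{-0.15\nu}$. The stationary law of $X$ is the expected occupation measure of a round started from $\varpi$, divided by $\E_\varpi T\ge\frac12$. By Lemma \ref{l:round}, its mass outside $\K_+$ is at most
\[
 4v^De^{-0.15\nu}e^{v^{7/8}}+2e^{-c_0\eta_0^2v/2}\le e^{-cv}.
\]
The case of odd $n$ is symmetric.

\emph{Proof of (b).} Let $x_*$ be a start state with $\delta(x_*)=0$ and $u(x_*)=0$. For even $n$, \eqref{e:drift} shows that the number of rounds needed to reach $U>0.85$ has mean at most $C\nu v^D$. So $\E\tau_v\le e^{o(v)}$ by Lemma \ref{l:round}. The first holding time gives $\E\tau_v\ge c/v$.

For odd $n$, the mirror image of \eqref{e:drift} shows that each round starts with $u>0.3$ with probability at most $3v^De^{-0.15\nu}$. Each round fails with probability at most $e^{-c_0\eta_0^2v}$. So for small $c>0$, with probability tending to one, the first $e^{2cv}$ rounds are successful and stay in $\K_-$. Each lasts at least one unit of time, and (b) follows. \qed

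\section{Proof of Theorem \ref{t:mather}}\label{s:mather}

We use the field $\hat b=\mu b$ on $\T^\ell$. On the sets $\OO_\delta$, the actions for $\hat b$ and for $b$ are comparable after a time change, so we may work with $b$. For $\rx\in\Z_2^D$ with $u(\rx)\in[\frac14,\frac34]$, let $p(\rx)$ be the following state. The control is at the midpoint of the start edge, $z=0$, the data registers are at $h(0,\rx_i)$, and the other registers and the probe are at $h(0)$. We claim that
\begin{equation}\label{e:iff}
 \V(p(\rx),p(\ry))=0\quad\Longleftrightarrow\quad u(\rx)=u(\ry).
\end{equation}

Suppose that $u(\rx)=u(\ry)$. For a suitable sign, the sequence $\rx^{(k)}$ from the proof of Lemma \ref{l:prog} converges to $\ry$. Indeed, if $\rx\ne\ry$, one of the two expansions ends in digits $Q-1$ and the other in zeros, and we take the sign that produces the carry. If $\rx=\ry$, we take a sign for which carries do not propagate indefinitely.

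Follow Step 3 of Lemma \ref{l:end}, passing the first toll of this sign at which $\rt\equiv0\pmod{2^k}$. Let the first halving of $\rt$ return $2^{k-1}$, so that (P3) makes exactly $k$ turns. Before the start edge, wait and push $Z$ along its orbit so that $Y_0$ and $Z$ are within $C2^{-k}$ of $h(0)$ when the cycle is completed. The endpoint tends to $p(\ry)$ as $\eta\to0$, and the action is at most $C\eta^2\eta^{-3/2}\to0$. Since $\V$ is continuous, $\V(p(\rx),p(\ry))=0$.

Conversely, let $\gamma$ be a path from $p(\rx)$ to $p(\ry)$ of small action $I$. Divide it into rounds as in Section \ref{s:proof}, using $W_t=\int_0^te^{-(t-s)}(\dot\gamma-b(\gamma))ds$. By the Cauchy--Schwarz inequality, their noises satisfy $\sum\eta_j^2\le CI$, so no round fails. By Lemma \ref{l:cycle} and \eqref{e:par}, the $j$-th round changes $u$ by at most $C(\eta_{j-1}^2+\eta_j^2)$, where the first term is absent for the first round. The control of $\gamma-W$ crosses the midpoint of the start edge at a speed bounded below. So $\gamma$ consists of complete rounds after it is shortened or extended by a time that tends to zero with $I$. Letting $I\to0$ gives $u(\rx)=u(\ry)$, which proves \eqref{e:iff}.

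By \eqref{e:iff}, every $p(\rx)$ lies in the Aubry set. The class of $p(\rx)$ depends continuously on $\rx$, and two such classes coincide exactly when the values of $u$ do. The map $u$ is a continuous surjection from a compact set onto $[\frac14,\frac34]$, hence a quotient map. We thus obtain a continuous injection of $[\frac14,\frac34]$ into the Mather quotient. \qed

\end{document}
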